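\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{propn}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\def\v{\varphi}\def\g{\gamma}\def\e{\epsilon}\def\d{\delta}\def\s{\sigma}
\def\Om{\Omega}\def\om{\omega}
\def\E{\mathbb E}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\cP{\mathcal P}\def\cF{\mathcal F}\def\cO{\mathcal O}
\def\ton{\underset{n\to\infty}\longrightarrow}
\def\bul{\smallskip\par\noindent$\bullet\ \ $}
\def\sms{\smallskip\par\noindent}

\begin{document}

\title{Local limit theory for mixing stationary processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A stable or Gaussian limit theorem for an absolutely regular stationary process always implies the corresponding local limit theorem in total variation. If the process is $\phi$-mixing and the index of the limit law exceeds one, it implies the uniform local limit theorems of Gnedenko and Stone. No mixing rate, Markov property or spectral gap is needed. For positive processes with infinite mean, we deduce a renewal theorem for the associated infinite measure preserving transformations.
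\end{abstract}

\maketitle

\subsection*{\sl Overview}
Aaronson and Zweim\"uller [AZ] derived stable limit theorems for positive stationary processes from mixing conditions. For independent summands, every such theorem can be sharpened to a {\it local limit theorem} (LLT), which describes the chance that the sum takes a given value or falls in a given bounded interval. For dependent summands, LLTs have relied on further structure, such as a Markov property or a spectral gap. We show that mixing is enough. We prove an {\it LLT in total variation} for all absolutely regular processes with a stable or Gaussian limit, and a {\it uniform LLT} for all $\phi$-mixing ones whose limit has index greater than one.

The first proof is by {\it renormalization}. Resampling finite blocks shows that the laws of the partial sums form a convolution semigroup, up to errors which are small in total variation. An $L^2$ contraction then shows that these errors cannot accumulate.

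The second proof uses a {\it sliding window}. By stationarity, the probability of a given value is a normalized expected local time of the moving sum. This is a macroscopic quantity, to which the first theorem applies.

We then pass to Kakutani towers, and close with interval maps and two examples which mark the limits of the uniform theorem.

\section{Definitions and Preliminaries}

\subsection*{\sl Stationary processes}
Let $E$ be a standard Borel space and let $\Om=E^\Z$, with coordinates $X_j$, shift $S$, and an $S$-invariant probability $P$. Let $\v:\Om\to\R$ be a measurable function of $X_0$, and put
$$\v_{[a,b)}:=\sum_{a\le j<b}\v\circ S^j,\qquad \v_n:=\v_{[0,n)}.$$
We use the $\s$-algebras of the {\it past}, the {\it future}, and the {\it outside} of a block,
$$\cP_a:=\s(X_j:j<a),\qquad \cF_b:=\s(X_j:j\ge b),\qquad \cO_{[a,b)}:=\cP_a\vee\cF_b,$$
and write $\cO_n:=\cO_{[0,n)}$. This setting includes every real stationary sequence. It also includes the probability preserving fibred systems of [AZ], with an observable measurable with respect to the partition: take the process of names and extend it to negative times.

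\subsection*{\sl Mixing}
The {\it distance} between two probabilities is $\sup_C|Q(C)-Q'(C)|$. The process is called
\bul {\it absolutely regular} (or {\it $\beta$-mixing}) if $\beta(r)\to0$, where $\beta(r)$ is the distance between the joint law of $(X_j)_{j<0}$ and $(X_j)_{j\ge r}$ and the product of their laws;
\bul {\it $\phi$-mixing} if $\phi(r)\to0$, where
$$\phi(r):=\sup\{|P(B\mid A)-P(B)|:\ A\in\cP_0,\ P(A)>0,\ B\in\cF_r\};$$
\bul {\it reverse $\phi$-mixing} if $(X_{-j})_{j\in\Z}$ is $\phi$-mixing.

\begin{rem}\label{R_mix}
\

{\bf a)} Both kinds of $\phi$-mixing imply absolute regularity, which implies that $S$ is mixing; see [Br].

{\bf b)} The {\it $\vartheta_\mu$-mixing} condition of [AZ] asks for a probability $\mu\sim P$ on $\cF_0$ and numbers $\vartheta_\mu(r)\to0$ such that
$$|P(A\mid\cF_{k+r})-P(A)|\le\vartheta_\mu(r)\,\tfrac{d\mu}{dP}\circ S^{k+r}\qquad\text{for }A\in\s(X_0,\dots,X_{k-1}).$$
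Taking the supremum over a countable generating algebra and integrating gives $\beta(r)\le\vartheta_\mu(r)$. So all these processes are absolutely regular.

{\bf c)} Three applications of the definition of $\beta$ show that, for $n>2r$,
\begin{equation}\label{eq_three}
\begin{gathered}
\text{the joint law of $(X_j)_{r\le j<n-r}$ and $(X_j)_{j\notin[0,n)}$}\\
\text{is within distance $3\beta(r)$ of the product of their laws.}
\end{gathered}
\end{equation}
\end{rem}

\subsection*{\sl Limit laws}
Our standing hypothesis will be that
\begin{equation}\label{eq_SL}
\frac{\v_n-c_n}{b_n}\ton Z\quad\text{in distribution},
\end{equation}
where $Z$ has a nondegenerate stable law of index $\g\in(0,2]$, the $c_n$ are constants, and $b_n>0$ is regularly varying of index $1/\g$. The case $\g=2$ is the central limit theorem. By a theorem of Ibragimov ([IL], Theorem 18.1.1), every nondegenerate limit theorem with $b_n\to\infty$ for an absolutely regular process has this form.

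The density $f$ of $Z$ is bounded, uniformly continuous and of bounded variation, and $|\widehat f(t)|=e^{-c|t|^\g}$ for some $c>0$. We put
$$g_n(y):=\frac1{b_n}f\Big(\frac{y-c_n}{b_n}\Big).$$

\subsection*{\sl The span}
To {\it resample} the block $[a,b)$ of $\om\in\Om$ is to draw $\om'$ from the conditional law $P(\,\cdot\mid\cO_{[a,b)})(\om)$. If $\om$ has law $P$, then so does $\om'$, and the two agree outside the block. Let $\Delta_\ell:=\v_\ell(\om')-\v_\ell(\om)$ be the change in the sum caused by resampling $[0,\ell)$. Let $H$ be the closed subgroup of $\R$ generated by the supports of all the $\Delta_\ell$.

We call $\v$ {\it non-arithmetic} if $H=\R$. If $H=d\Z$ with $d>0$, we call $d$ the {\it span} of $\v$. In this case $\v_{[a,b)}$ mod $d$ is $\cO_{[a,b)}$-measurable. For independent variables these are the classical notions. In general they agree with the usual cohomological ones (Proposition \ref{P_span}).

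When $H\ne\{0\}$, let $U$ be independent of the process and uniform on $[0,h)$. Here $h:=d$ if $H=d\Z$, and $h>0$ is arbitrary if $H=\R$. We write
\bul $\nu_n$ for the law of $\v_n$, and $p_n$ for the density of $\v_n+U$;
\bul $q_n$ for the conditional density of $\v_n+U$ given $\cO_n$.

\section{Results on stationary processes}

Our first result says that, once the span is taken into account, the weak convergence \eqref{eq_SL} holds in total variation. This remains so when the entire past and future of the block are known.

\begin{theorem}[{\bf Local limit theorem in total variation}]\label{T_TV}
Suppose that the process is absolutely regular and satisfies \eqref{eq_SL}. Then $H\ne\{0\}$, and
\begin{equation}\label{eq_TV}
\E\,\|q_n-g_n\|_1\ton0.
\end{equation}
In particular:
\sms{\bf(a)} If $\v$ is integer valued with span $d$, then
$$\sum_{k\in\Z}\big|P(\v_n=k)-d\,P(\v_n\equiv k\bmod d)\,g_n(k)\big|\ton0.$$
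\sms{\bf(b)} If $\v$ is non-arithmetic, then for every bounded interval $I$,
$$\int_\R\big|P(\v_n\in y+I)-|I|\,g_n(y)\big|\,dy\ton0.$$
\end{theorem}

\begin{rem}
\

{\bf a)} For $d=1$, part (a) reads $\sum_k|P(\v_n=k)-g_n(k)|\to0$. For general $d$, it shows that this holds if and only if $\v_n$ mod $d$ is asymptotically uniform.

{\bf b)} For independent summands, LLTs are due to Gnedenko (see [IL], Chapter 4), Prokhorov [P] and Stone [St]. They are known for Markov chains ([N], [MPP], [DS]), and for dynamical systems with a spectral gap or a suitable inducing scheme ([GH], [AD1], [ADSZ], [G], [MPT]). The passage from an integral to a local theorem is also known when the sum has an independent or conditionally independent part ([DT], [DM], [PP]). Several of these papers treat situations not considered here, such as non-stationary chains, or observables depending on infinitely many coordinates. We know of no earlier LLT in which dependence is restricted only through a mixing coefficient.
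\end{rem}

Total variation does not control individual probabilities. The second result does.

\begin{theorem}[{\bf Uniform local limit theorem}]\label{T_unif}
Suppose that the process is $\phi$-mixing or reverse $\phi$-mixing, and satisfies \eqref{eq_SL} with $\g\in(1,2]$.
\sms{\bf(a)} If $\v$ is integer valued with span $d$, then
$$\sup_{k\in\Z}\ b_n\big|P(\v_n=k)-d\,P(\v_n\equiv k\bmod d)\,g_n(k)\big|\ton0.$$
\sms{\bf(b)} If $\v$ is non-arithmetic, then for every bounded interval $I$,
$$\sup_{y\in\R}\ b_n\big|P(\v_n\in y+I)-|I|\,g_n(y)\big|\ton0.$$
\end{theorem}

\begin{rem}
\

{\bf a)} Ibragimov's central limit theorem ([IL], Theorems 18.2.3 and 18.5.1) gives \eqref{eq_SL} with $\g=2$, $c_n=n\E\v$ and $b_n^2=\s_n^2:=\operatorname{Var}\v_n$, for every $\phi$-mixing process with $\s_n\to\infty$ and $\E|\v|^{2+\d}<\infty$ for some $\d>0$. Thus every such process which is integer valued with span $1$ satisfies
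$$\sup_{k\in\Z}\Big|\s_nP(\v_n=k)-\tfrac1{\sqrt{2\pi}}\,e^{-(k-n\E\v)^2/2\s_n^2}\Big|\ton0,$$
however slowly it mixes.

{\bf b)} Theorem \ref{T_unif} fails if $\phi$-mixing is weakened to absolute regularity, and it fails for every $\g<1$ (Examples \ref{Ex1} and \ref{Ex2}). We do not decide the case $\g=1$, nor whether a fast mixing rate restores the uniform theorem in those two situations.
\end{rem}

\subsection*{\sl Inversion: Kakutani towers and renewals}
Let $\v$ be $\N$-valued. Its {\it Kakutani tower} is the transformation $T$ of $\{(\om,i):1\le i\le\v(\om)\}$ which sends $(\om,i)$ to $(\om,i+1)$ if $i<\v(\om)$, and to $(S\om,1)$ otherwise. It preserves the measure $\mathfrak m$ which agrees with $P$ on each level. We identify $\Om$ with the bottom level, and put
$$a(n):=\sum_{j\ge1}P(\v_j\le n)=\sum_{k=1}^n\mathfrak m(\Om\cap T^{-k}\Om).$$

\begin{theorem}[{\bf Renewal theorem}]\label{T_ren}
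Suppose that the process is absolutely regular, that $\v$ is $\N$-valued with span $1$, and that $a(n)$ is regularly varying of index $\g\in(0,1)$. Suppose that \eqref{eq_SL} holds with $c_n=0$, $a(b_n)\sim n$ and $\E Z^{-\g}=1$. Then for all measurable $A,B\subset\Om$,
$$\frac1{a(n)}\sum_{k=1}^n\Big|\mathfrak m(A\cap T^{-k}B)-\mathfrak m(A)\mathfrak m(B)\,\frac{\g\,a(k)}k\Big|\ton0.$$
\end{theorem}

\begin{rem}
\

{\bf a)} By Theorem 2.1(a) of [AZ], the last hypothesis holds for every $\vartheta_\mu$-mixing fibred system with $a(n)$ as above and $n\vartheta_\mu(\d a(n))/a(n)\to0$ for all $\d>0$. So Theorem \ref{T_TV} applies to all the processes in that theorem with $\g<1$, and Theorem \ref{T_ren} applies to those of span $1$.

{\bf b)} The conclusion is the {\it rational weak mixing} of [A], where it is proved for towers over Gibbs--Markov and AFU maps. For independent variables it goes back to [GL].
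\end{rem}

\section{Resampling and loss of memory}

To use a mixing condition, one must leave gaps between blocks. The sum over a gap is only of order one, but it may depend on both neighbouring blocks, and this matters for a local theorem. In this section we show that it can be absorbed.

Statements like the next two lemmas occur in Berbee's renewal theory [Be], and in work on the exactness of skew products ([AD2], [ADSZ]). The first proof combines Lin's duality [L] with an essential value argument in the sense of [Sch].

\begin{lem}[{\bf Asymptotic translation invariance}]\label{L_inv}
Suppose that $S$ is ergodic and $H\ne\{0\}$. Then for every $R>0$,
$$\E\sup_{|j|\le R}\|q_n(\cdot-j)-q_n\|_1\ton0.$$
\end{lem}

\begin{proof}
For $j\in\R$ put $\theta_n(j):=\E\|q_n(\cdot-j)-q_n\|_1$. Let $K_n$ be the set of real $F\in L^\infty(\mathrm{Leb}\times P)$ with $|F|\le1$ which are measurable with respect to the $\s$-algebra generated by $\cO_n$ and by $(s,\om)\mapsto s+\v_n(\om)$. Writing $\bar F(s,\om):=\frac1h\int_0^hF(s+u,\om)\,du$, we have by duality
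$$\theta_n(j)=\sup_{F\in K_n}\E\big(\bar F(j,\cdot)-\bar F(0,\cdot)\big).$$
The sets $K_n$ are weak$^*$ compact and decrease with $n$. Hence $\theta_n(j)$ decreases to a limit $\theta(j)$, and
$$\theta(j)=\E\big(\bar F(j,\cdot)-\bar F(0,\cdot)\big)\qquad\text{for some }F\in\bigcap_nK_n.$$
The function $\bar F$ is $\frac2h$-Lipschitz in $s$. For each $n$ it has the form $\bar F(s,\om)=\bar F_n(s+\v_n(\om),\om)$, for a.e.\ $\om$ and all $s$, where $\bar F_n$ is $\cO_n$-measurable in its second argument.

Suppose that $j$ lies in the support of $\Delta_\ell$. Resample the block $[n,n+\ell)$ of $\om$ to obtain $\om'$, and let $\Delta^{(n)}$ be the change in the sum over this block. The representation of $\bar F$ by $\bar F_{n+\ell}$ gives
$$\bar F(0,\om')=\bar F(\Delta^{(n)},\om)\qquad\text{a.s.}$$
Both $\om$ and $\om'$ have law $P$, and $\bar F(0,\cdot)$ can be approximated in $L^1(P)$ by functions of finitely many coordinates. Therefore
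$$\E\,|\bar F(\Delta^{(n)},\om)-\bar F(0,\om)|=\E\,|\bar F(0,\om')-\bar F(0,\om)|\ton0.$$
Given $\e>0$, let $w(\om)$ be the conditional probability, given $\om$, that $|\Delta_\ell-j|<\e$. Then $\E w>0$. By stationarity and the Lipschitz bound,
$$\varlimsup_{n\to\infty}\E\big(|\bar F(j,\cdot)-\bar F(0,\cdot)|\;w\circ S^n\big)\le\tfrac{2\e}h\,\E w.$$
Averaging over $n$ and using the ergodic theorem, we get $\theta(j)\le2\e/h$. Thus $\theta(j)=0$.

Since $\|q_n(\cdot-j)-q_n\|_1\le2|j|/h$, the function $\theta$ is continuous. It is also even and subadditive, so it vanishes on $H$. If $H=d\Z$, then $q_n$ is a step function with steps of length $d$. Hence $\theta_n(j)=\frac jd\,\theta_n(d)$ for $0\le j\le d$, and $\theta$ vanishes on all of $\R$ in this case too. Finally, the bound $2|j|/h$ reduces the supremum over $|j|\le R$ to a maximum over a finite net.
\end{proof}

\begin{lem}[{\bf Loss of memory}]\label{L_mem}
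Suppose that the process is absolutely regular and satisfies \eqref{eq_SL}. Then $H\ne\{0\}$, and
\begin{equation}\label{eq_mem}
\E\|q_n-p_n\|_1\ton0.
\end{equation}
Moreover, there are numbers $\e_m\to0$ such that
\begin{equation}\label{eq_semi}
\|p_n-p_m^{*k}*\nu_{n-km}\|_1\le k\,\e_m\qquad\text{for }k,m\ge1,\ n\ge km.
\end{equation}
\end{lem}

\begin{proof}
Fix $r$, and for $n>2r$ write $\v_n=M_n+G_n$ with $M_n:=\v_{[r,n-r)}$. The variables $G_n$ are tight.

Suppose that $H=\{0\}$. Then $\v_n$ is $\cO_n$-measurable. Take $r$ with $3\beta(r)<\frac14$, and then $R$ with $P(|G_n|>R)<\frac14$ for all $n$. By \eqref{eq_three},
$$\sup_yP(|M_n-y|\le R)\ge P(|M_n-\v_n|\le R)-3\beta(r)>\tfrac12.$$
This contradicts \eqref{eq_SL}, because $b_n\to\infty$ and $Z$ has no atoms.

Now let $r$ be arbitrary, and let $q'$ be the conditional density of $M_n+U$ given $\cO_{[r,n-r)}$. Since $G_n$ is measurable with respect to this $\s$-algebra, the conditional density of $\v_n+U$ is $q'(\cdot-G_n)$. By Lemma \ref{L_inv} and tightness,
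$$\E\|q'(\cdot-G_n)-q'\|_1\ton0.$$
So the joint law of $\v_n+U$ and $(X_j)_{j\notin[0,n)}$ changes by $o(1)$ if we replace $\v_n$ by $M_n$. By \eqref{eq_three}, it is therefore within $3\beta(r)+o(1)$ of a product measure, and hence within $6\beta(r)+o(1)$ of the product of its own marginals. As $r$ is arbitrary, \eqref{eq_mem} follows.

Put
$$\e_m:=\E\|q_m-p_m\|_1+\sup_{|j|\le h}\|p_m(\cdot-j)-p_m\|_1.$$
This tends to $0$ by \eqref{eq_mem} and Lemma \ref{L_inv}. For $n\ge m$ the sum $\v_{[m,n)}$ is $\cO_m$-measurable, so that $p_n=\E\,q_m(\cdot-\v_{[m,n)})$. Hence
$$\|p_n-p_m*\nu_{n-m}\|_1\le\E\|q_m-p_m\|_1.$$
As $p_{n-m}$ is the convolution of $\nu_{n-m}$ with the density of $U$, we also have $\|p_n-p_m*p_{n-m}\|_1\le\e_m$. Using the second estimate $k-1$ times and then the first gives \eqref{eq_semi}.
\end{proof}

The next result is not needed for the theorems. It shows that the condition ``span $1$'' for integer valued $\v$, and the condition ``non-arithmetic'', are the aperiodicity conditions of [GH] and [ADSZ].

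\begin{propn}[{\bf Identifying the span}]\label{P_span}
Let the process be absolutely regular, and let $t\in\R$. Then $tH\subset2\pi\Z$ if and only if
\begin{equation}\label{eq_cob}
e^{it\v}=\lambda\,\psi/\psi\circ S\qquad\text{a.s.}
\end{equation}
for some constant $\lambda$ and some measurable $\psi$, both of modulus one. Any such $\psi$ is $\cF_0$-measurable.
\end{propn}

\begin{proof}
If \eqref{eq_cob} holds, then $\psi=\lambda^{-n}e^{it\v_n}\psi\circ S^n$ for all $n$. Approximating $\psi$ on the right by a function of finitely many coordinates, and taking $n$ large, shows that $\psi$ is $\cF_0$-measurable. Resampling $[n,n+\ell)$ therefore multiplies $\psi$ by $e^{it\Delta^{(n)}}$. It also changes $\psi$ by $o(1)$ in $L^1$ as $n\to\infty$. Since $\Delta^{(n)}$ has the law of $\Delta_\ell$, we get $e^{it\Delta_\ell}=1$ a.s.

Conversely, let $tH\subset2\pi\Z$. Then $\chi_{[a,b)}:=\exp(it\v_{[a,b)})$ is $\cO_{[a,b)}$-measurable. Put $\e:=\frac1{16}$ and fix $r$ with $\beta(r)<\e$. We can approximate $\chi_{[0,r)}$ within $\e$ in $L^1$ by a function $u_I$, where $u_1,u_2,\dots$ are finitely many $\cP_0$-measurable functions of modulus one, and the index $I$ depends on finitely many $X_j$ with $j\ge r$. Likewise, we approximate $\chi_{[-r,0)}$ by $v_J$, where $v_1,v_2,\dots$ are $\cF_0$-measurable and $J$ depends on finitely many $X_j$ with $j<-r$. Then
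$$\E\big|\chi_{[0,n)}-\chi_{[r,n-r)}\,u_I\,(v_J\circ S^n)\big|\le2\e.$$

For large $n$, the triple $(\chi_{[r,n-r)},I,J\circ S^n)$ depends only on the block $[r,n-r)$. The functions $\chi_{[0,n)}$, $u_k$ and $v_l\circ S^n$ are $\cO_n$-measurable. By \eqref{eq_three} and Fubini's theorem, the triple can be replaced by a constant $(z,k,l)$, at the cost of raising the error to $8\e=\frac12$.

Let $V$ be the unitary operator $Vv:=e^{it\v}\,v\circ S$ on $L^2(P)$. We have shown that $\max_{k,l}|\langle V^n\bar v_l,u_k\rangle|\ge\frac12$ for all large $n$. By Wiener's lemma on spectral measures, $V$ has an eigenfunction. Its modulus is constant by ergodicity, which gives \eqref{eq_cob}.
\end{proof}

\section{Approximate semigroups and convergence in total variation}

In this section the hypotheses of Theorem \ref{T_TV} are in force. The errors in \eqref{eq_semi} come with no rate, so they cannot be summed over scales. We control them by a contraction instead. It is driven by the following weak, but uniform, Fourier estimate.

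\begin{lem}[{\bf High frequencies}]\label{L_freq}
For every $A>0$,
$$\varlimsup_{n\to\infty}\ \sup_{|t|\ge A/b_n}|\widehat p_n(t)|\le e^{-cA^\g}.$$
\end{lem}

\begin{proof}
Let $n_i\to\infty$ and $|t_i|\ge A/b_{n_i}$. Passing to a subsequence, we may assume that either $\inf_i|t_i|>0$ or $t_i\to0$. In the first case, Lemma \ref{L_inv} gives
$$2|\widehat p_{n_i}(t_i)|\le\|p_{n_i}(\cdot-\pi/t_i)-p_{n_i}\|_1\to0.$$
In the second case, let $m_i\le n_i$ be the least $m$ with $|t_i|b_m\ge A$. Then $m_i\to\infty$, and $|t_i|b_{m_i}\to A$ because $b_{m+1}\sim b_m$. By \eqref{eq_semi} with $k=1$, and then \eqref{eq_SL},
$$|\widehat p_{n_i}(t_i)|\le|\widehat p_{m_i}(t_i)|+\e_{m_i}\to|\widehat f(A)|=e^{-cA^\g}.\qedhere$$
\end{proof}

\subsection*{\sl Square integrable components}
As in Prokhorov's proof for independent variables [P], we split off a good part of the law and use the fact that it spreads under convolution. Call $\s$ a {\it half} of $p_m$ if $0\le\s\le p_m$ and $\int\s\ge\frac12$.

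Fix $k\ge3$, let $m:=\lfloor n/k\rfloor$, and let $\s$ be a half of $p_m$. Put $\rho:=p_m-\s$ and
$$\tau:=\big(p_m^{*(k-1)}-\rho^{*(k-1)}\big)*p_m*\nu_{n-km}.$$
Then $\tau\ge0$ and $\int\tau\le1$. By \eqref{eq_semi},
\begin{equation}\label{eq_tau1}
\|p_n-\tau\|_1\le2^{1-k}+k\e_m.
\end{equation}
If $|x|\le1$ and $|y|\le\frac12$, then $|x^{k-1}-y^{k-1}|\le2|x-y|$. Hence $|\widehat\tau|\le2|\widehat\s||\widehat p_m|$. Lemma \ref{L_freq} and Plancherel's theorem now give, for each $A$ and all sufficiently large $n$,
\begin{equation}\label{eq_tau2}
\frac1{2\pi}\int_{|t|\ge A/b_m}|\widehat\tau(t)|^2\,dt\le16\,e^{-2cA^\g}\|\s\|_2^2.
\end{equation}

\begin{lem}[{\bf Contraction}]\label{L_half}
There is a constant $C$ such that every $p_n$ has a half $\s$ with $\|\s\|_2^2\le C/b_n$.
\end{lem}

\begin{proof}
Let $D_n:=b_n\inf\|\s\|_2^2$, the infimum being over the halves of $p_n$. This is finite, since $p_n\le1/h$. Carry out the construction above with $k=3$. For large $n$, \eqref{eq_tau1} shows that $\min(\tau,p_n)$ is a half of $p_n$. Using $|\widehat\tau|\le1$ for $|t|<A/b_m$, and \eqref{eq_tau2} elsewhere, we obtain
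$$D_n\le\frac{b_n}{b_m}\Big(\frac A\pi+16\,e^{-2cA^\g}D_m\Big).$$
Here $b_n/b_m\to3^{1/\g}$. With $A$ large and fixed, we get $D_n\le C'+\frac12D_{\lfloor n/3\rfloor}$ for all large $n$. So $(D_n)$ is bounded.
\end{proof}

\subsection*{Proof of Theorem \ref{T_TV}}
By Lemma \ref{L_mem}, to prove \eqref{eq_TV} it suffices to show that $\|p_n-g_n\|_1\to0$.

Fix $k\ge3$ and $A,R,\d>0$. Construct $\tau$ from the half of $p_m$ given by Lemma \ref{L_half}. Let $\mathfrak n$ be the centred normal density with standard deviation $\d b_n$. Then $0\le1-\widehat{\mathfrak n}(t)\le\min(1,(\d b_nt)^2)$. Splitting the frequencies at $A/b_m$ and using \eqref{eq_tau2}, we get
$$\varlimsup_{n\to\infty}b_n\|\tau-\tau*\mathfrak n\|_2^2\le C_k\big(A^5\d^4+e^{-2cA^\g}\big),$$
where $C_k$ does not depend on $A$ or $\d$. Let $J_n:=[c_n-Rb_n,c_n+Rb_n]$. By \eqref{eq_tau1} and the Cauchy--Schwarz inequality,
$$\varlimsup_{n\to\infty}\int_{J_n}|p_n-p_n*\mathfrak n|\le2^{2-k}+\big(2RC_k(A^5\d^4+e^{-2cA^\g})\big)^{1/2}.$$

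By \eqref{eq_SL} and Scheff\'e's lemma, $\|p_n*\mathfrak n-g_n*\mathfrak n\|_1\to0$. Also, $\|g_n*\mathfrak n-g_n\|_1$ does not depend on $n$ and tends to $0$ with $\d$. Letting $\d\to0$, then $A\to\infty$, then $k\to\infty$, we conclude that $\int_{J_n}|p_n-g_n|\to0$. Both functions are probability densities, and $\int_{J_n}g_n=P(|Z|\le R)$ is as close to $1$ as we please. This proves \eqref{eq_TV}.

In case (a), $q_n$ equals $P(\v_n=k\mid\cO_n)/d$ on $[k,k+d)$, for each $k\equiv\v_n$ mod $d$. The total variation of the function $g_n$ is $O(1/b_n)$. So \eqref{eq_TV} gives
\begin{equation}\label{eq_cond}
\E\sum_{k\in\Z}\big|P(\v_n=k\mid\cO_n)-d\,1_{[\v_n\equiv k\bmod d]}\,g_n(k)\big|\ton0,
\end{equation}
and (a) follows by taking the expectation inside the absolute value.

In case (b), take $h=|I|$. Then $P(y-h<\v_n\le y)=h\,p_n(y)$, and a bounded translation changes $g_n$ by $o(1)$ in $L^1$. \qed

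\section{Local times and the uniform theorem}

Time reversal changes neither $H$ nor the laws of the sums. We may therefore assume in this section that the process is $\phi$-mixing, and that \eqref{eq_SL} holds with $\g>1$. Note that $N/b_N\to\infty$.

We first bound the time which the sums can spend near a curve chosen with knowledge of the past.

\begin{lem}[{\bf Local time on a curve}]\label{L_time}
There is a constant $C$ with the following property. For all $N\ge1$ and all $\cP_0$-measurable $y_1,\dots,y_N$, the count
$$L:=\#\{1\le x\le N:\ |\v_x-y_x|\le1\}$$
satisfies $\E L^2\le C(N/b_N)^2$.
\end{lem}

\begin{proof}
Let $\Lambda_N\le N$ be the supremum of $\|\E(L\mid\cP_0)\|_\infty$ over all such curves. It is non-decreasing in $N$. The variables $y_{x'}-\v_x$ are $\cP_x$-measurable. So by stationarity, the conditional expectation given $\cP_x$ of the number of times $x'>x$ counted by $L$ is at most $\Lambda_N$. Expanding the square, as in Khas'minskii's lemma [Kh], we get
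\begin{equation}\label{eq_Kh}
\E(L^2\mid\cP_0)\le\Lambda_N(1+2\Lambda_N).
\end{equation}
It remains to show that $\Lambda_N=O(N/b_N)$.

Put $\e:=\frac1{64}$. Choose $r$ with $\phi(r)\le\e$, then $R$ with $P(|\v_r|>R)\le\e$, and $\d\in(0,1)$ with $\d^{1-1/\g}<\frac14$. Let $N$ be large, let $M:=\lfloor\d N\rfloor$, and let $L'$ count only the times $x>M$. We claim that there is a constant $K$, independent of $N$ and of the curve, such that
\begin{equation}\label{eq_claim}
P(L'>KN/b_N\mid\cP_0)\le4\e\qquad\text{a.s.}
\end{equation}

For a sequence $z=(z_x)$, put
$$\widetilde L(z):=\#\{M<x\le N:\ |\v_{[2r,x)}-z_x|\le R+1\}.$$
Suppose first that $z$ is not random. With $Y:=\v_{[2r,M)}+U$, we have
$$\widetilde L(z)\le\#\{M<x\le N:\ |Y+\v_{[M,x)}-z_x|\le R+1+h\}.$$
By \eqref{eq_TV}, the joint law of $Y$ and $(X_j)_{j\ge M}$ is within $o(1)$ of the law under which they are independent and $Y$ has density $g_{M-2r}$. This density is $O(1/b_N)$. Under the latter law, the count on the right therefore has mean $O(N/b_N)$, uniformly in $z$. By Markov's inequality there is a $K$ such that, for all large $N$,
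\begin{equation}\label{eq_det}
\sup_zP(\widetilde L(z)>KN/b_N)\le\e.
\end{equation}

Now write $\v_x=\v_r+\v_{[r,2r)}+\v_{[2r,x)}$ and take $z_x:=y_x-\v_r$. On the event $|\v_{[r,2r)}|\le R$ we have $L'\le\widetilde L(z)$. The complement of this event lies in $\cF_r$, so it has conditional probability at most $2\e$ given $\cP_0$. The sequence $z$ is $\cP_r$-measurable, and the conditional law of $(X_j)_{j\ge2r}$ given $\cP_r$ is a.s.\ within distance $\phi(r)$ of its unconditional law. So \eqref{eq_det} gives
$$P(\widetilde L(z)>KN/b_N\mid\cP_r)\le2\e.$$
This proves \eqref{eq_claim}.

By \eqref{eq_Kh}, \eqref{eq_claim} and the Cauchy--Schwarz inequality,
$$\Lambda_N\le\Lambda_M+KN/b_N+\tfrac14(1+2\Lambda_N).$$
Put $\lambda_N:=b_N\Lambda_N/N$. Since $(M/b_M)/(N/b_N)\to\d^{1-1/\g}<\frac14$, it follows that $\lambda_N\le\frac12\lambda_M+2K+1$ for all large $N$. Hence $(\lambda_N)$ is bounded.
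\end{proof}

\subsection*{Proof of Theorem \ref{T_unif}}
We treat both cases together. In case (a), let $U^*:=0$ and $I:=\{0\}$, and let $y$ range over $\Z$. In case (b), let $U^*:=U$, let $I$ be a bounded interval, and let $y$ range over $\R$. Put
$$\Phi_n(y):=P(\v_n+U^*\in y+I).$$
We shall prove that
\begin{equation}\label{eq_equi}
\lim_{\d\to0}\ \varlimsup_{n\to\infty}\ \sup_y\ \sup_{j\in H,\ |j|\le\d b_n}b_n|\Phi_n(y+j)-\Phi_n(y)|=0.
\end{equation}

Let $N:=\lfloor n/2\rfloor$, and consider the moving sums $W_x:=\v_{[x,x+n)}$ and the counts
$$\Sigma(y):=\#\{1\le x\le N:\ W_x+U^*\in y+I\}.$$
By stationarity, $\E\Sigma(y)=N\Phi_n(y)$. We decompose $W_x$ in two ways.

First, $W_x=\v_{[x,n)}+\v_x\circ S^n$, where the first term is $\cP_n$-measurable. So $\Sigma(y)$ is at most a sum of boundedly many counts of the kind in Lemma \ref{L_time}, shifted by $n$. Thus
\begin{equation}\label{eq_L2}
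\sup_y\E\,\Sigma(y)^2\le C(N/b_N)^2.
\end{equation}

Second, all the windows $[x,x+n)$ contain the block $B:=[N,n)$. Let $X_{B^c}$ denote the coordinates outside $B$. For fixed $y$ there is then a function $\Psi$ such that, for all $j$,
$$\Sigma(y+j)=\Psi(\v_B+U^*-j,\ X_{B^c}).$$
Let $Q_j$ be the law of $(\v_B+U^*-j,X_{B^c})$. For $j\in H$, the total variation norm of $Q_j-Q_0$ is
\begin{align*}
\|Q_j-Q_0\|&=\E\|q_{n-N}(\cdot+j)-q_{n-N}\|_1\\
&\le2\,\E\|q_{n-N}-g_{n-N}\|_1+\|f(\cdot+j/b_{n-N})-f\|_1.
\end{align*}
(In case (a), adding $U$ does not affect this norm, because $\v_B$ mod $d$ is determined by $X_{B^c}$.) By \eqref{eq_TV}, the right side tends to $0$, uniformly for $|j|\le\d b_n$, as $n\to\infty$ and then $\d\to0$. The Cauchy--Schwarz inequality gives
\begin{align*}
N|\Phi_n(y+j)-\Phi_n(y)|&=\Big|\int\Psi\,d(Q_j-Q_0)\Big|\\
&\le\|Q_j-Q_0\|^{1/2}\big(\E\Sigma(y+j)^2+\E\Sigma(y)^2\big)^{1/2}.
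\end{align*}
Together with \eqref{eq_L2}, this proves \eqref{eq_equi}.

In case (a), put $e_n(y):=\Phi_n(y)-d\,P(\v_n\equiv y\bmod d)\,g_n(y)$. In case (b), put $e_n(y):=\Phi_n(y)-|I|\,g_n(y)$. Since $f$ is uniformly continuous, \eqref{eq_equi} also holds with $e_n$ in place of $\Phi_n$. By Theorem \ref{T_TV}, $e_n\to0$ in $\ell^1(\Z)$ or $L^1(\R)$ respectively. Averaging $e_n(y+j)$ over $j\in H\cap[-\d b_n,\d b_n]$, and letting $n\to\infty$ and then $\d\to0$, we obtain $\sup_yb_n|e_n(y)|\to0$.

This is (a). In case (b), it is the assertion for $\v_n+U$. As $0\le U<h$, the probability $P(\v_n\in y+I)$ lies between the values of $\Phi_n(y)$ for two intervals whose lengths differ from $|I|$ by at most $h$. Since $h$ is arbitrary, (b) follows. \qed

\section{Kakutani towers}

\subsection*{Proof of Theorem \ref{T_ren}}
Put $v_j(k):=P(A\cap[\v_j=k]\cap S^{-j}B)$, so that $\mathfrak m(A\cap T^{-k}B)=\sum_{j\ge1}v_j(k)$ for $k\ge1$. We first show that
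\begin{equation}\label{eq_mllt}
\sum_{k}|v_j(k)-P(A)P(B)g_j(k)|\underset{j\to\infty}\longrightarrow0.
\end{equation}
Changing $A$ and $B$ changes $v_j$ in $\ell^1$ by at most the sum of the measures of the symmetric differences. So we may assume that $A$ and $B$ depend only on the coordinates in $[-r,r)$. Then $A$, $S^{-j}B$ and $G_j:=\v_j-\v_{[r,j-r)}$ are all $\cO_{[r,j-r)}$-measurable. By \eqref{eq_cond}, $v_j$ is within $o(1)$ in $\ell^1$ of
$$k\mapsto\E\big(1_{A\cap S^{-j}B}\;g_{j-2r}(k-G_j)\big).$$
The $G_j$ are tight, $b_{j-2r}\sim b_j$, and $S$ is mixing. This gives \eqref{eq_mllt}.

For $\d\in(0,1)$, let $J_n$ be the set of integers in $[\d a(n),a(n)/\d]$. The errors in \eqref{eq_mllt}, summed over $j\in J_n$, amount to $o(a(n))$. By regular variation, $b_j/n-(j/a(n))^{1/\g}\to0$ uniformly for $j\in J_n$. Hence, uniformly for $1\le k\le n$,
$$\frac n{a(n)}\sum_{j\in J_n}g_j(k)=\Gamma_\d(k/n)+o(1),\qquad \Gamma_\d(t):=\int_\d^{1/\d}x^{-1/\g}f(tx^{-1/\g})\,dx.$$
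As $\d\downarrow0$, $\Gamma_\d(t)$ increases to $\g t^{\g-1}\E Z^{-\g}=\g t^{\g-1}$. So $\eta(\d):=1-\int_0^1\Gamma_\d(t)\,dt$ tends to $0$. By the regular variation of $a$,
$$\varlimsup_{n\to\infty}\frac1{a(n)}\sum_{k=1}^n\Big|\sum_{j\in J_n}v_j(k)-P(A)P(B)\frac{\g\,a(k)}k\Big|\le\eta(\d).$$
The same calculation with $A=B=\Om$ evaluates $\sum_{j\in J_n}P(\v_j\le n)$. It shows that the remaining terms satisfy
$$\sum_{k=1}^n\sum_{j\notin J_n}v_j(k)\le a(n)-\sum_{j\in J_n}P(\v_j\le n)=(\eta(\d)+o(1))\,a(n).$$
Letting $\d\to0$ completes the proof. \qed

\section{Interval maps and counterexamples}

\subsection*{\sl Interval maps}
The RU maps of [AZ] are the uniformly expanding, piecewise monotonic interval maps which satisfy Rychlik's condition. They may have countably many branches, and infinitely many different branch images. When weakly mixing, they are exponentially $\vartheta_\mu$-mixing for their absolutely continuous invariant probability ([AN]; see the final section of [AZ]). So the condition $n\vartheta_\mu(\d a(n))/a(n)\to0$ holds whenever $a(n)$ is regularly varying of positive index. Combining Theorem 2.1(a) of [AZ] with Theorems \ref{T_TV} and \ref{T_ren} and Proposition \ref{P_span}, we obtain

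\begin{propn}[{\bf Local limit theorem for RU maps}]
Let $S$ be a weakly mixing RU map with absolutely continuous invariant probability $P$, and let $\v$ be $\N$-valued and constant on each branch. Suppose that $a(n)$ is regularly varying of index $\g\in(0,1)$, and that \eqref{eq_cob} has no solution for $0<t<2\pi$. Then, with $c_n=0$ and $b$ asymptotically inverse to $a$,
$$\sum_k|P(\v_n=k)-g_n(k)|\ton0,$$
and the Kakutani tower satisfies the conclusion of Theorem \ref{T_ren}.
\end{propn}

\subsection*{\sl The hypotheses of the uniform theorem}
Theorem \ref{T_TV} applies to both of the following processes, but in each case $\sup_kb_nP(\v_n=k)$ is unbounded.

\begin{example}[Absolute regularity is not enough]\label{Ex1}
Take a stationary, aperiodic renewal process on $\Z$ whose lifetime exceeds $n$ with probability of order $n^{-s}$, where $1<s<\frac32$. At the renewal times, let the summands be independent and uniform on $\{-1,0,1\}$. At all other times, let them be $0$.

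This is a function of a stationary, irreducible, aperiodic Markov chain with countably many states, so it is absolutely regular. The number of renewals obeys the law of large numbers, so the central limit theorem holds with $b_n=\sqrt n$. However, $P(\v_n=0)$ is at least the probability that $[0,n)$ contains no renewal. This is of order $n^{1-s}$, which is much larger than $n^{-1/2}$.
\end{example}

\begin{example}[$\phi$-mixing is not enough when $\g<1$]\label{Ex2}
Fix $\g\in(0,1)$ and $s\in(1,1/\g)$, and let $k_i:=\lfloor2^{i/\g}\rfloor$. Let $(\zeta_n)_{n\in\Z}$ and $(\iota_n)_{n\in\Z}$ be independent i.i.d.\ sequences. Here $\zeta_n\in\N$ has $P(\zeta_n>x)\sim x^{-\g}$, and $P(\iota_n=i)$ is proportional to $2^{-is}$ for $i\ge0$. Put $\xi_n^{(0)}:=\zeta_n$, and for $i\ge1$,
$$\xi_n^{(i)}:=\begin{cases}\xi_n^{(i-1)}&\text{if }\iota_n\ne i,\\[2pt]
\max\Big(1,\ k_i-\sum_{j=1}^{2^i-1}\xi_{n-j}^{(i-1)}\Big)&\text{if }\iota_n=i.\end{cases}$$
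The process is $X_n:=\xi_n^{(\iota_n)}$, with $\v:=X_0$.

By induction, $\xi_n^{(i)}$ depends only on the $(\zeta_j,\iota_j)$ with $n-2^{i+1}<j\le n$. Let $C_r$ be the event that $2^{\iota_n+1}\le n$ for all $n\ge r$. For every $B\in\cF_r$, the event $B\cap C_r$ is independent of $\cP_0$, and so is $C_r$. Hence
$$\phi(r)\le1-P(C_r)=O(r^{1-s}).$$

Next, $|X_n-\zeta_n1_{[\iota_n=0]}|\le k_{\iota_n}$, and $P(k_{\iota_n}>x)=O(x^{-\g s})$. Thus $n^{-1/\g}\sum_{0\le j<n}k_{\iota_j}\to0$ in probability. So \eqref{eq_SL} holds with $c_n=0$, $b_n=n^{1/\g}$, and a positive stable limit.

Finally, let $n=2^i$. We have $\v_n=k_i$ whenever
$$\iota_{n-1}=i,\qquad \max_{0\le j<n-1}\iota_j<i,\qquad \sum_{0\le j<n-1}(\zeta_j+k_{\iota_j})<k_i.$$
The first event is independent of the other two, and has probability of order $n^{-s}$. The probability of the second tends to $1$, and that of the third tends to a positive limit. Therefore $b_nP(\v_n=k_i)\ge\mathrm{const}\cdot n^{1/\g-s}\to\infty$.
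\end{example}

\end{document}
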